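# Balls and triangles have no Schauder basis of exponentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L^2$ of a ball or a simplex in $\mathbb R^d$, $d\ge2$, has no Schauder basis of exponentials, in any ordering. This follows from a flux condition that every Lipschitz domain with such a basis must satisfy. In particular, a convex polygon has such a basis if and only if it is centrally symmetric. We also construct a bounded open subset of $\mathbb R$ on which no exponential system is both complete and uniformly minimal.

## 1. Introduction

Write $e_\lambda(t)=e^{2\pi i\lambda\cdot t}$, where $\lambda\in\mathbb R^d$. Given a bounded set $S\subset\mathbb R^d$, is there a sequence $(\lambda_j)$ such that every $f\in L^2(S)$ has a unique norm-convergent expansion $\sum_j a_je_{\lambda_j}$? That is, does $L^2(S)$ have a *Schauder basis* of exponentials?

### Previous results

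The known negative results concern orthogonal bases and Riesz (unconditional) bases.

- Kozma, Nitzan and Olevskii [KNO] constructed a bounded subset of $\mathbb R$ with no Riesz basis of exponentials.
- Wan [W] and Ortega-Cerdà [OC] independently proved that balls and triangles have none. Wan also treats shells, finite unions of balls, and convex polytopes with a facet parallel to no other facet. Ortega-Cerdà also treats convex domains with $C^2$ boundary and gives a boundary criterion for further sets.

In the positive direction, Debernardi and Lev [DL] proved that a centrally symmetric convex polytope whose faces of all dimensions are centrally symmetric has a Riesz basis of exponentials. Every bounded convex domain has a complete and minimal exponential system [OC].

Schauder bases lie between Riesz bases and complete minimal systems. Semenov [Se] constructed a Schauder basis of exponentials on an interval that is not a Riesz basis. He pointed out that the theorems on balls and triangles do not rule out Schauder bases. The distinction can decide an existence problem: $L^2(\mathbb R)$ has no Riesz basis of translates of one function [OZ], but it does have a Schauder basis of translates [SC].

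### New results

Let $d\ge2$, and let $S\subset\mathbb R^d$ be a bounded open set with Lipschitz boundary. Let $\nu$ be its outer unit normal and $\sigma$ the $(d-1)$-dimensional Hausdorff measure. Call a Borel set $\Gamma\subset\partial S$ *detached* if
$$\sigma\big((\Gamma+\xi)\cap(\partial S\setminus\Gamma)\big)=0\qquad\text{for every }\xi\in\mathbb R^d .$$

A finite or infinite sequence of nonzero vectors $x_j$ is *$K$-basic*, where $K\ge1$, if
$$\Big\|\sum_{j\le m}a_jx_j\Big\|\le K\Big\|\sum_{j\le n}a_jx_j\Big\|$$
for all $m\le n$ and all scalars $a_j$. Every Schauder basis is $K$-basic for some $K$. Put $Q_R=[-R/2,R/2]^d$ and
$$D^+(\Lambda)=\limsup_{R\to\infty}\ \sup_x R^{-d}\,\#\big(\Lambda\cap(x+Q_R)\big).$$

**Theorem 1.** *Suppose that $\int_\Gamma\nu\,d\sigma\ne0$ for some detached set $\Gamma\subset\partial S$. Then $L^2(S)$ has no Schauder basis of exponentials. Moreover, for each $K$ there is $\tau>0$ such that the frequency set of every $K$-basic sequence of exponentials in $L^2(S)$ satisfies $D^+(\Lambda)\le|S|-\tau$.*

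For a ball, take $\Gamma$ to be a hemisphere. It is detached because distinct spheres meet in a $\sigma$-null set. For a simplex, take $\Gamma$ to be a facet.

**Corollary 2.**

(a) *If a convex body in $\mathbb R^d$, $d\ge2$, has a Schauder basis of exponentials, then it is centrally symmetric and almost every boundary point lies in a facet (a face of dimension $d-1$). In particular, strictly convex bodies and convex bodies with $C^2$ boundary have no such basis.*

(b) *For a convex polygon, the following are equivalent: it has a Schauder basis of exponentials; it has a Riesz basis of exponentials; it is centrally symmetric.*

(c) *The interior of a $C^2$ Jordan curve in the plane, convex or not, has no Schauder basis of exponentials.*

To my knowledge, (b), (c) and the symmetry assertion in (a) are new even for Riesz bases.

A system $(x_j)$ is *$M$-minimal* if $|a_i|\le M\|\sum_j a_jx_j\|$ for every finite sum and every $i$. It is *uniformly minimal* if this holds for some $M$. A $K$-basic sequence of exponentials in $L^2(S)$ is $2K|S|^{-1/2}$-minimal. The next theorem therefore strengthens the main result of [KNO].

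**Theorem 3.** *There is a nonempty open set $S\subset(0,1)$ such that no exponential system is both complete and uniformly minimal in $L^2(S)$. In particular, $L^2(S)$ has no Schauder basis of exponentials.*

### Method and credit

The starting point is Nitzan's proof [N] of Landau-type density bounds without Riesz bounds, which builds on [OU, NO]. One discards a subspace whose dimension is controlled by a Hilbert–Schmidt estimate. One then counts dimensions with the identity
$$\dim W=\int_{\mathbb R^d}\|P_We_x\|^2_{L^2(E)}\,dx, \tag{1}$$
where $P_W$ is the orthogonal projection onto a subspace $W\subset L^2(E)$. This is [N, Lemma 2.2], attributed there to earlier work on Gabor systems. It is Plancherel's theorem summed over an orthonormal basis of $W$.

We apply this count to sets that differ from $S$ in a thin boundary layer. The main new ingredient is a determinant inequality (Section 3), which takes the place of the Riesz bounds. Comparing translates of $S$ is an idea from [KNO]. Section 4 is related to the finite approximations in [W] and the control measure in [OC]. The flux condition is modelled on the condition of Kolountzakis and Papadimitrakis [KP] for orthogonal bases on polytopes.

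**Notation.** We write $\|f\|_E$ for the $L^2(E)$ norm, $\hat f(x)=\int f\,\overline{e_x}$, and $E^r=\{t:\operatorname{dist}(t,E)<r\}$.

## 2. Counting dimensions

In this section $S\subset\mathbb R^d$, $d\ge1$, is any nonempty bounded open set.

If $\{e_\lambda\}_{\lambda\in\Lambda}$ is $M$-minimal in $L^2(S)$, then for $\lambda\ne\mu$ in $\Lambda$,
$$1\le M\|e_\lambda-e_\mu\|_S\le C_SM|\lambda-\mu|.$$
So $\Lambda$ is separated, with a constant depending only on $S$ and $M$.

An *array* is a family of sets $\Lambda_R\subset Q_R$, indexed by a sequence $R\to\infty$, whose exponential systems are $M$-minimal in $L^2(S)$ for one fixed $M$. Put $n=n_R=\#\Lambda_R$. By separation, $n=O(R^d)$. We call the array

- *critical* if $\liminf n_R/R^d\ge|S|$;
- *$K$-basic* if each of its systems is $K$-basic in some order.

Limits in $R$ are always taken with all other parameters fixed.

Let $X_R=\operatorname{span}\{e_\lambda:\lambda\in\Lambda_R\}$. For an integrable weight $w\ge0$, define the Gram matrix $G(w)$ by
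$$\langle G(w)a,a\rangle=\int\Big|\sum_{\lambda\in\Lambda_R} a_\lambda e_\lambda\Big|^2w,$$
and put $G(E)=G(\mathbf 1_E)$.

Translating a function in $X_R$ multiplies its coefficients by unimodular numbers. Hence $G(E+h)$ is unitarily equivalent to $G(E)$. For the same reason, being $M$-minimal or $K$-basic passes from $S$ to all its translates. The diagonal entries of $G(S)^{-1}$ are the squared norms of the coefficient functionals, so
$$\operatorname{tr}G(S)^{-1}\le M^2n. \tag{2}$$

**Lemma 4.** *Given an array and a bounded measurable set $E$, there are subspaces $Y_R\subset X_R$ of codimension at most $|E|R^d+o(R^d)$, and numbers $\theta_R\to0$, such that*
$$\|f\|_E^2\le\theta_R\|f\|_S^2\qquad(f\in Y_R).$$

*Proof.* Fix $\theta>0$. Take the eigenvectors of $G(E)$ with eigenvalues greater than $\theta^2$, and let $W\subset L^2(E)$ be the span of the corresponding functions. A unit vector of $W$ has coefficients of $\ell^2$ norm at most $1/\theta$. Therefore
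$$\|P_We_x\|_E^2\le\min\Big(|E|,\ \theta^{-2}\sum_{\lambda\in\Lambda_R}|\widehat{\mathbf 1_E}(x-\lambda)|^2\Big).$$
In (1), use the first bound on $Q_{R+2\sqrt R}$ and the second elsewhere. This gives
$$\dim W\le|E|(R+2\sqrt R)^d+\theta^{-2}n\int_{|x|\ge\sqrt R}|\widehat{\mathbf 1_E}|^2=|E|R^d+o(R^d).$$

By (2), $G(S)$ has at most $\theta M^2n$ eigenvalues below $\theta$. If $a$ is orthogonal to both families of eigenvectors, then $f=\sum a_\lambda e_\lambda$ satisfies
$$\|f\|_E^2\le\theta^2|a|^2\le\theta\|f\|_S^2.$$
Now let $\theta=\theta_R\to0$ sufficiently slowly. ∎

**Lemma 5.** *If $\{e_\lambda\}_{\lambda\in\Lambda}$ is complete and $M$-minimal in $L^2(S)$, then the sets $\Lambda\cap Q_R$ form a critical array.*

*Proof.* Let $g_\lambda\in L^2(S)$ be the biorthogonal functions, so that $\|g_\lambda\|_S\le M$. Let $\phi\in C_c^\infty(S)$ be real.

The series $\sum_\lambda\hat\phi(\lambda-x)g_\lambda$ converges absolutely in $L^2(S)$. It has the same inner product as $\phi e_x$ with every $e_\mu$, $\mu\in\Lambda$. By completeness it equals $\phi e_x$. Pairing with $e_x$ gives
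$$\int\phi=\sum_{\lambda\in\Lambda}\hat\phi(\lambda-x)\hat g_\lambda(x).$$

Integrate this over $x\in Q_R$. We have $|\hat g_\lambda|\le M|S|^{1/2}$, the function $\hat\phi$ decays rapidly, and $\Lambda$ is separated. So replacing $\sum_{\Lambda}\int_{Q_R}$ by $\sum_{\Lambda\cap Q_R}\int_{\mathbb R^d}$ causes an error $O(R^{d-1})$. Each resulting integral equals $\widehat{\phi g_\lambda}(\lambda)$, which has modulus at most $1+M\|1-\phi\|_S$. Thus
$$R^d\int\phi\le\big(1+M\|1-\phi\|_S\big)\,\#(\Lambda\cap Q_R)+O(R^{d-1}).$$
Divide by $R^d$, let $R\to\infty$, and then let $\phi\to1$ in $L^2(S)$. ∎

## 3. A determinant inequality for basic sequences

We use Arveson's distance formula [A] in finite dimensions. Let $\Pi_j$ be the orthogonal projection onto the span of the first $j$ vectors of an orthonormal basis. Then the operator-norm distance from a matrix $b$ to the upper triangular matrices equals $\max_j\|(1-\Pi_j)b\Pi_j\|$.

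The next lemma is a matrix analogue of two classical facts: the logarithm of an $A_2$ weight is in BMO, and $\|b\|_2^2\lesssim\|b\|_{\rm BMO}\|b\|_1$. Its first step is the analytic conjugation trick of Coifman, Rochberg and Weiss [CRW].

**Lemma 6.** *Let $W\ge1$ be an operator on an $n$-dimensional complex Hilbert space. Let $x_1,\dots,x_n$ be a basis that is $K$-basic for both norms $\|x\|$ and $\|W^{1/2}x\|$. Suppose that $\|W^{1/2}x_j\|\le K\|x_j\|$ for all $j$. Then $b=\log W$ satisfies*
$$\operatorname{tr}b^2\le288K^2\operatorname{tr}b .$$

*Proof.* **Step 1: $b$ is within $16K^2$ of a nilpotent operator.**

Let $P_j$ be the partial sum projections of the basis, with $P_0=0$. The entire function $z\mapsto W^zP_jW^{-z}$ is bounded on the strip $0\le\operatorname{Re}z\le\frac12$, and has norm at most $K$ on both boundary lines. By the three lines theorem, its norm is at most $K$ throughout the strip. Put $\tilde P_j=W^{1/4}P_jW^{-1/4}$. Cauchy's estimate at $z=\frac14$ gives
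$$\|\tilde P_j\|\le K,\qquad\|b\tilde P_j-\tilde P_jb\|\le4K.$$

The $\tilde P_j$ are the partial sum projections of the basis $y_j=W^{1/4}x_j$. Let $(\varphi_j)$ be its Gram–Schmidt orthonormalization, with associated orthogonal projections $\Pi_j$. Since $\tilde P_j\Pi_j=\Pi_j$ and $(1-\Pi_j)\tilde P_j=0$,
$$\|(1-\Pi_j)b\Pi_j\|=\|(1-\Pi_j)(b\tilde P_j-\tilde P_jb)\Pi_j\|\le4K. \tag{3}$$

For $s\ge1$ we have $0\le\log s\le2s^{1/4}$. Hence
$$\|by_j\|\le2\|W^{1/2}x_j\|\le2K\|x_j\|\le2K\|y_j\|.$$
Write $\varphi_j=\alpha y_j+\tilde P_{j-1}\varphi_j$, so that $\|\alpha y_j\|\le2K$. Applying (3) to the second term gives
$$0\le\langle b\varphi_j,\varphi_j\rangle\le2K\cdot2K+4K\cdot K=8K^2 .$$

By (3) and Arveson's formula, some upper triangular matrix lies within $4K$ of $b$. Its diagonal entries have modulus at most $4K+8K^2$. Deleting them leaves a nilpotent matrix $N$ with $\|b-N\|\le16K^2$.

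**Step 2: the trace estimate.** After division by $16K^2$, it suffices to prove the following: if $b\ge0$, $\|u\|\le1$ and $N=b-u$ is nilpotent, then $\operatorname{tr}b^2\le18\operatorname{tr}b$.

For $|z|=\frac12$ we have $\|z(1-zu)^{-1}\|\le1$ and
$$1=\det(1+zN)=\det(1-zu)\,\det\big(1+z(1-zu)^{-1}b\big).$$
Recall that $|\det(1+T)|\le e^{\|T\|_1}$, where $\|\cdot\|_1$ is the trace norm. It follows that
$$g(z):=-\log|\det(1-zu)|=\operatorname{Re}\sum_{m\ge1}\frac{z^m}{m}\operatorname{tr}u^m\le\operatorname{tr}b .$$

The nonnegative function $\vartheta\mapsto\operatorname{tr}b-g(e^{i\vartheta}/2)$ has mean $\operatorname{tr}b$. Its second Fourier coefficient is $-\frac1{16}\operatorname{tr}u^2$. Hence $|\operatorname{tr}u^2|\le16\operatorname{tr}b$. Finally, $\operatorname{tr}N^2=0$ gives
$$\operatorname{tr}b^2=2\operatorname{tr}(bu)-\operatorname{tr}u^2\le18\operatorname{tr}b.\qquad∎$$

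From here through Section 5, $S$ is a bounded open set with Lipschitz boundary and $d\ge2$. We use two standard geometric facts.

First, $|S\cap B(s,r)|\ge c_Sr^d$ for $s\in S$ and $0<r\le1$. Second, if $F$ is a compact subset of a finite union of translates of $\partial S$, then
$$|F^\varepsilon|=2\varepsilon\,\sigma(F)+o(\varepsilon)\qquad(\varepsilon\to0). \tag{4}$$
This is the equality of Minkowski content and Hausdorff measure for closed sets that are Lipschitz images of bounded subsets of $\mathbb R^{d-1}$ [F, 3.2.39].

**Proposition 7.** *There is $A=A(S,K)$ such that, for every $K$-basic array and every sufficiently small $\varepsilon>0$,*
$$\det G(S^\varepsilon)\le e^{A\varepsilon R^d}\det G(S)\qquad\text{for all large }R.$$

*Proof.* Put $w_0(t)=|S\cap B(t,2\varepsilon)|/|B(0,2\varepsilon)|$. This is an average of indicators of translates of $S$. Averaging the squared basis inequality shows that our exponentials are $K$-basic in $L^2(w_0)$.

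On $S^\varepsilon$ we have $w_0\ge c$, where $c\in(0,1]$ depends only on $S$. Put $w=\min(1,w_0/c)$. Then
$$w_0\le w\le w_0/c,\qquad\mathbf 1_{S^\varepsilon}\le w\le\mathbf 1_{S^{2\varepsilon}},\qquad\int w\le|S|/c .$$

Give $X_R$ the inner product of $L^2(S)$, and define $W\ge1$ by $\langle Wf,f\rangle_S=\int|f|^2w$. Lemma 6 applies with the constant $K'=K/\sqrt c$. For $b=\log W$ we have
$$\log\frac{\det G(S^\varepsilon)}{\det G(S)}\le\log\frac{\det G(w)}{\det G(S)}=\operatorname{tr}b .$$

Apply Lemma 4 to $E=S^{2\varepsilon}\setminus S$, which has measure $O(\varepsilon)$ by (4). On $Y_R$ we have $\langle Wf,f\rangle_S\le(1+\theta_R)\|f\|_S^2$. By the min–max principle, for large $R$ the number $\ell$ of eigenvalues of $b$ exceeding $\theta_R$ is at most $C\varepsilon R^d$, where $C=C(S)$. Cauchy–Schwarz and Lemma 6 give
$$\operatorname{tr}b\le\sqrt{\ell\operatorname{tr}b^2}+n\theta_R\le\tfrac12\operatorname{tr}b+144K'^2\ell+o(R^d).$$
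So $A=288K'^2C+1$ works. ∎

## 4. Decoupling of boundary layers

Fix an array. For a nonempty bounded open set $V$, let $k_V(s,t)$ be the reproducing kernel of $X_R$ with the inner product of $L^2(V)$.

**Proposition 8.** *After passing to a subsequence in $R$, there is a bounded Borel function $q$ on $\partial S$ with the following property.*

*Let $\Gamma_1,\Gamma_2\subset\partial S$ be compact. Suppose that $q|_{\Gamma_1}$ is continuous and that $\sigma(\Gamma_1\cap(\Gamma_2-\xi))=0$ for all $\xi$. Then for every $\delta>0$ there is $\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$ and every compact $I\subset\Gamma_1^\varepsilon$,*
$$\limsup_{R\to\infty}R^{-d}\int_I\int_{\Gamma_2^\varepsilon}|k_{S^\varepsilon}(s,t)|^2\,ds\,dt\le\delta\varepsilon .$$

*Proof.* **Step 1: properties of the kernels.** Put
$$u_V=R^{-d/2}k_V(\cdot,0),\qquad p_R(V)=\|u_V\|_V^2=R^{-d}\sup_{0\ne f\in X_R}\frac{|f(0)|^2}{\|f\|_V^2}.$$
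Since $X_R$ is translation invariant,
$$R^{-d/2}k_V(t+\xi,t)=u_{V-t}(\xi). \tag{5}$$

If $V\subset V'$, the reproducing property gives $\langle u_{V'},u_V\rangle_V=p_R(V')$. Also $\|u_{V'}\|_V^2\le p_R(V')$. Hence
$$\|u_V-u_{V'}\|_V^2\le p_R(V)-p_R(V'). \tag{6}$$
In particular, $p_R$ decreases as the set grows.

Suppose that $V$ contains $0$ and a translate of $S$. Fix a Schwartz function $\psi$ with $\hat\psi=1$ on $Q_1$. Every $f\in X_R$ satisfies $f(0)=\int f(s)R^d\psi(Rs)\,ds$. By $M$-minimality it also satisfies $\|f\|_\infty\le Mn\|f\|_V$. Splitting the integral over $V$ and its complement gives
$$|f(0)|\le\Big(R^{d/2}\|\psi\|_2+Mn\int_{\mathbb R^d\setminus RV}|\psi|\Big)\|f\|_V .$$
Since $\psi$ decays rapidly,
$$\limsup_{R\to\infty}p_R(V)\le\|\psi\|_2^2. \tag{7}$$

**Step 2: the function $q$.** Let $\mathcal V$ be the countable family of those finite unions of bounded open rational boxes that contain $\overline S-y$ for some $y\in\partial S$. Estimate (7) applies to each $V\in\mathcal V$.

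By a diagonal argument we may assume that, for every $V\in\mathcal V$, the measures $\mathbf 1_V|u_V|^2d\xi$ converge weakly to a measure $\mu_V$. Their masses $p_R(V)$ then converge to a number $p(V)\le\|\psi\|_2^2$. Define
$$q(y)=\sup\{p(V):V\in\mathcal V,\ \overline S-y\subset V\}.$$
The condition $\overline S-y\subset V$ is open in $y$. So $q$ is bounded and lower semicontinuous.

**Step 3: approximation by finitely many kernels.** Let $\Gamma_1,\Gamma_2$ be as in the statement, and fix $\eta>0$. Each $z\in\Gamma_1$ admits a set $V\in\mathcal V$ with $\overline S-z\subset V$ and $p(V)>q(z)-\eta$. By continuity of $q|_{\Gamma_1}$ and compactness, there are $V_1,\dots,V_m\in\mathcal V$ and $\rho>0$ such that every $y\in\Gamma_1$ has an index $j$ with
$$S^\rho-y\subset V_j,\qquad p(V_j)>q(y)-\eta. \tag{8}$$
These sets are chosen before $\varepsilon$.

Let $\varepsilon<\rho/2$, put $U=S^\varepsilon$, and let $I\subset\Gamma_1^\varepsilon$ be compact. Given $t_0\in I$, choose $y\in\Gamma_1$ with
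$$2r:=\varepsilon-|t_0-y|>0.$$
Choose $j$ as in (8), and choose $V\in\mathcal V$ with $\overline S-y\subset V\subset S^r-y$. For $|t-t_0|<r$ we have
$$V\subset U-t\subset V_j .$$
By (6), all such $t$ satisfy
$$\|u_{U-t}-u_{V_j}\|_{U-t}^2\le p_R(V)-p_R(V_j).$$
The right side does not depend on $t$, and its limit is at most $q(y)-p(V_j)<\eta$.

Cover $I$ by finitely many such balls $B(t_0,r)$. It follows that, for all large $R$, every $t\in I$ has an index $j$ with $\|u_{U-t}-u_{V_j}\|^2_{U-t}<\eta$ and $U-t\subset V_j$.

**Step 4: integration.** Put $\mu_R=\sum_j\mathbf 1_{V_j}|u_{V_j}|^2d\xi$ and $\mu=\sum_j\mu_{V_j}$. Since $\Gamma_2^\varepsilon\subset U$, Step 3 and (5) give, for large $R$,
$$R^{-d}\int_{\Gamma_2^\varepsilon}|k_U(s,t)|^2ds\le2\eta+2\mu_R(\Gamma_2^\varepsilon-t)\qquad(t\in I).$$

The function $\omega_\varepsilon(\xi)=|\Gamma_1^\varepsilon\cap(\Gamma_2^\varepsilon-\xi)|$ is continuous. By Fubini's theorem and weak convergence, the upper limit in the statement is at most
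$$2\eta|\Gamma_1^\varepsilon|+2\int\omega_\varepsilon\,d\mu .$$

By (4), $\omega_\varepsilon\le|\Gamma_1^\varepsilon|\le C\varepsilon$ for small $\varepsilon$, where $C=C(S)$. For each fixed $\xi$, (4) and the hypothesis on $\Gamma_1,\Gamma_2$ give
$$\omega_\varepsilon(\xi)=|\Gamma_1^\varepsilon|+|\Gamma_2^\varepsilon|-\big|(\Gamma_1\cup(\Gamma_2-\xi))^\varepsilon\big|=o(\varepsilon).$$
The finite measure $\mu$ does not depend on $\varepsilon$. So $\int\omega_\varepsilon\,d\mu=o(\varepsilon)$ by dominated convergence. Take $\eta=\delta/(4C)$, and then take $\varepsilon_0$ small. ∎

## 5. Proof of Theorem 1

It suffices to show that **no critical $K$-basic array exists**.

Indeed, a Schauder basis gives such an array by Lemma 5, because subsequences of $K$-basic sequences are $K$-basic. If the density assertion failed for some $K$, there would be cubes of sides $R_i\to\infty$, each containing more than $(|S|-1/i)R_i^d$ frequencies of some $K$-basic sequence. Translating these cubes to the origin multiplies the exponentials by a common unimodular function, and again gives such an array.

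Suppose, then, that a critical $K$-basic array exists. Pass to the subsequence given by Proposition 8.

**Step 1: a set of measure smaller than $|S|$.** Choose $h$ with $|h|=\frac12$ and
$$\beta:=\int_\Gamma h\cdot\nu\,d\sigma>0.$$
By the divergence theorem, $\int_{\partial S\setminus\Gamma}h\cdot\nu\,d\sigma=-\beta$. Put $\gamma=\beta/12$.

By Lusin's theorem and inner regularity, there are compact sets $\Gamma_1\subset\Gamma$ and $\Gamma_2\subset\partial S\setminus\Gamma$ such that $q|_{\Gamma_1}$ is continuous and
$$\sigma\big(\partial S\setminus(\Gamma_1\cup\Gamma_2)\big)<\gamma .$$
Since $\Gamma$ is detached, Proposition 8 applies to these sets. Fix $\chi\in C_c^\infty(\mathbb R^d)$ with $0\le\chi\le1$, equal to $0$ near $\Gamma_1$ and to $1$ near $\Gamma_2$.

For small $\varepsilon$, put
$$U=S^\varepsilon,\quad S'=S+\varepsilon h,\quad L=(\partial S)^\varepsilon,\quad L_0=L\setminus(\Gamma_1^\varepsilon\cup\Gamma_2^\varepsilon),$$
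$$I_0=\Gamma_1^\varepsilon\setminus S,\qquad J=\Gamma_2^\varepsilon\setminus S'.$$
Then $U=S\cup L$, $S'\subset U$ and $S\triangle S'\subset L$. The layers $\Gamma_1^\varepsilon$ and $\Gamma_2^\varepsilon$ are disjoint, so $|L_0|\le2\gamma\varepsilon$ by (4).

Since $|U|-|S|\le|L_0|+|I_0|+|\Gamma_2^\varepsilon\setminus S|$, we obtain
$$\begin{aligned}
|U|-|I_0|-|J|&\le|S|+|L_0|+\int_{\Gamma_2^\varepsilon}(\mathbf 1_{S'}-\mathbf 1_S)\\
&\le|S|+2|L_0|+\int_S\big(\chi(t+\varepsilon h)-\chi(t)\big)\,dt\\
&=|S|+2|L_0|+\varepsilon\int_{\partial S}\chi\,h\cdot\nu\,d\sigma+O(\varepsilon^2)\\
&\le|S|-(\beta-5\gamma)\varepsilon+O(\varepsilon^2).
\end{aligned}$$
Here $\beta-5\gamma>\beta/2$. So for every small $\varepsilon$ we can choose a compact set $I\subset I_0$ such that $E=U\setminus(I\cup J)$ satisfies
$$|E|<|S|-\beta\varepsilon/2. \tag{9}$$

**Step 2: three operator estimates.** Let $A$ be the constant of Proposition 7. Choose $\theta\in(0,1)$ and then $\delta>0$ so that
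$$2\sqrt{A/\log(1/\theta)}+2\sqrt\delta/\theta<\sqrt{\beta/2}. \tag{10}$$
Fix $\varepsilon$ small enough for Step 1, for Proposition 7, and for Proposition 8 with this $\delta$.

Give $X_R$ the inner product of $L^2(U)$. For measurable $F\subset U$, define $T_F$ on $X_R$ by $\langle T_Ff,f\rangle_U=\|f\|_F^2$. Then
$$0\le T_F\le1,\qquad T_I+T_J+T_E=1,\qquad\det T_F=\frac{\det G(F)}{\det G(U)} .$$
Below, $R$ is large and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm.

(i) *Each of $T_I$ and $T_J$ has at most $A\varepsilon R^d/\log(1/\theta)$ eigenvalues above $1-\theta$.*

Indeed, $I\cap S=\emptyset$ and $J\cap S'=\emptyset$, so $1-T_I\ge T_S$ and $1-T_J\ge T_{S'}$. Also $\det G(S')=\det G(S)$. By Proposition 7, both $\det(1-T_I)$ and $\det(1-T_J)$ are at least $e^{-A\varepsilon R^d}$. All eigenvalues lie in $[0,1]$, so the claim follows.

(ii) *$\|T_IT_J\|_{\rm HS}^2=\|T_JT_I\|_{\rm HS}^2\le\delta\varepsilon R^d+o(R^d)$.*

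This follows from Proposition 8, because
$$\operatorname{tr}(T_I^2T_J^2)\le\operatorname{tr}(T_IT_J)=\int_I\int_J|k_U(s,t)|^2\,ds\,dt .$$

(iii) *There is an orthogonal projection $P$ of rank at least $\beta\varepsilon R^d/2$ with $\|T_EP\|_{\rm HS}^2=o(R^d)$.*

Let $P$ project onto the space $Y_R$ given by Lemma 4 for $E$. The rank bound follows from (9) and criticality. Since $S\subset U$,
$$\|T_EP\|_{\rm HS}^2\le\operatorname{tr}(PT_EP)\le n\theta_R.$$

**Step 3: the contradiction.** Let $\Pi$ be the spectral projection of $T_I$ for $(1-\theta,1]$. Then $\|(1-\Pi)f\|_U\le\theta^{-1}\|(1-T_I)f\|_U$ for all $f\in X_R$. Moreover,
$$(1-T_I)T_IP=T_I(T_J+T_E)P.$$
Hence
$$\|T_IP\|_{\rm HS}\le\|\Pi\|_{\rm HS}+\theta^{-1}\big(\|T_IT_J\|_{\rm HS}+\|T_EP\|_{\rm HS}\big).$$
The analogous estimate holds with $I$ and $J$ interchanged. Since $P=T_IP+T_JP+T_EP$, statements (i)–(iii) give
$$\sqrt{\beta\varepsilon R^d/2}\le\|P\|_{\rm HS}\le\Big(2\sqrt{A/\log(1/\theta)}+2\sqrt\delta/\theta\Big)\sqrt{\varepsilon R^d}+o(R^{d/2}).$$
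As $R\to\infty$, this contradicts (10). ∎

## 6. Proof of Corollary 2

**(a)** Let $S$ be the interior of the body. By Theorem 1, $\int_\Gamma\nu\,d\sigma=0$ for every detached $\Gamma$.

Two Lipschitz hypersurfaces have the same tangent plane at almost every common point [M, Proposition 10.5]. So for each $\xi$,
$$\nu(y+\xi)=\pm\nu(y)\quad\text{for $\sigma$-a.e. }y\in\partial S\cap(\partial S-\xi). \tag{11}$$

*Symmetry.* Let $m=\nu_*\sigma$ be the surface area measure of $S$, and put $\check m(Z)=m(-Z)$. Let $Z$ be a Borel subset of an open hemisphere $\{v:h\cdot v>0\}$. By (11), the set $\nu^{-1}(Z\cup-Z)$ is detached. Therefore
$$\int_Zh\cdot v\,d(m-\check m)(v)=0.$$
As $Z$ and $h$ are arbitrary, $m=\check m$. Minkowski's theorem states that the surface area measure determines a convex body up to translation [Sc, §8.1]. So $S$ is a translate of $-S$.

*Facets.* There are at most countably many facets. Let $N$ be the set of boundary points that have a unique normal and lie in no facet.

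Every hyperplane $H$ satisfies $\sigma(N\cap H)=0$. Indeed, $H\cap\partial S$ is a facet, or a convex set of dimension at most $d-2$, or the relative boundary of a convex subset of $H$.

We claim that $\Gamma=\{y\in N:h\cdot\nu(y)>0\}$ is detached. Fix $\xi$. By (11), almost every $y\in\Gamma$ with $y+\xi\in\partial S\setminus\Gamma$ falls under one of two cases:

- the point $y+\xi$ lies in a facet;
- $\nu(y+\xi)=-\nu(y)$.

If the second case occurs at all, a hyperplane separates $S$ from $S-\xi$, and it contains $\overline S\cap(\overline S-\xi)$. So the points $y$ in both cases lie in countably many hyperplanes, and hence form a null set. This proves the claim.

It follows that $\int_\Gamma h\cdot\nu\,d\sigma=0$, so $\sigma(\Gamma)=0$. Letting $h$ run over the coordinate vectors and their negatives gives $\sigma(N)=0$.

A strictly convex body has no facets. A $C^2$ convex body has positive principal curvatures near a boundary point farthest from the origin, so an open piece of its boundary meets no facet.

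**(b)** Every Riesz basis is a Schauder basis. A Schauder basis forces central symmetry by (a). A centrally symmetric convex polygon has a Riesz basis by [DL].

**(c)** Let $\kappa$ be the signed curvature, normalized so that $\int_{\partial S}\kappa\,d\sigma=2\pi$. The vector $\kappa\nu$ is minus the curvature vector of the curve, and does not depend on orientation.

By Rolle's theorem, two $C^2$ curves have equal curvature vectors at every non-isolated common point. The isolated common points are countable. Hence $\{y:\kappa(y)\nu(y)\in Z\}$ is detached for every Borel set $Z\subset\mathbb R^2$.

If a Schauder basis existed, Theorem 1 would give $\int F(\kappa\nu)\cdot\nu\,d\sigma=0$ for every simple Borel map $F:\mathbb R^2\to\mathbb R^2$. Approximating $F(v)=v$ uniformly on the range of $\kappa\nu$ gives $\int\kappa\,d\sigma=0$, a contradiction. ∎

## 7. Proof of Theorem 3

**The set.** Let $m_1=4$ and $m_{k+1}=16m_k^2$. Then
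$$\sum_k\frac1{m_k}<\frac13,\qquad\sum_{l>k}\frac1{m_l}\le\frac1{8m_k^2}.$$
For positive integers $N_k$, put
$$F_k=\bigcup_{i=0}^{N_k-1}\Big(\frac i{N_k},\ \frac i{N_k}+\frac1{m_kN_k}\Big),\qquad D_k=\bigcup_{l<k}F_l,\qquad S=\bigcup_kF_k .$$
Thus $|F_k|=1/m_k$.

The set $D_k$ is a finite union of intervals, and $|F_k\setminus D_k|\to(1-|D_k|)/m_k$ as $N_k\to\infty$. We can therefore choose the $N_k$ inductively so that
$$|F_k\setminus D_k|\ge\frac1{2m_k},\qquad\big|D_k+[0,1/N_k]\big|\le|D_k|+\frac1{8m_k}.$$

By Lemma 5, it suffices to show that $S$ has no critical array. Suppose it has one. The sets $\Lambda_R$ are uniformly separated, so the classical Bessel inequality for separated frequencies (see [N, Lemma 4.1]) gives $G((0,1))\le B$, with $B$ independent of $R$. Let $0<s_1\le\dots\le s_n$ be the eigenvalues of $G(S)$.

**Claim.** *For each fixed $k$ and all large $R$, at least $R/(10m_k)$ of the $s_i$ are at most $4B/m_k$.*

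Write $m=m_k$ and $h_j=j/(mN_k)$ for $0\le j<m$. Put
$$E=\bigcup_{j=0}^{m-1}\big((S\setminus F_k)+h_j\big).$$
Then
$$|E|\le|D_k|+\frac1{8m}+m\sum_{l>k}\frac1{m_l}\le|D_k|+\frac1{4m}\le|S|-\frac1{4m}.$$
The sets $F_k+h_j$ are disjoint subsets of $(0,1)$. Therefore
$$\frac1m\sum_{j=0}^{m-1}G(S+h_j)\le G(E)+\frac Bm .$$

By Lemma 4, criticality and the bound $G(S)\le B$, for large $R$ there is a subspace of $\mathbb C^n$ of dimension $\ell\ge R/(5m)$ on which $\langle G(E)a,a\rangle\le(B/m)|a|^2$. So for some $j$, the compression of $G(S+h_j)$ to this subspace has trace at most $2B\ell/m$.

The matrix $G(S+h_j)$ has the same eigenvalues as $G(S)$. By eigenvalue interlacing,
$$s_1+\dots+s_\ell\le2B\ell/m.$$
At least half of these $\ell$ numbers are therefore at most $4B/m$. This proves the claim.

**Conclusion.** Fix $k_0$. Since $m_{k+1}\ge2m_k$, we have $\sum_{k:\,m_k\le x}m_k\le2x$ for every $x>0$. For large $R$, the claim and (2) give
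$$\frac{k_0R}{10}\le\sum_{k\le k_0}m_k\,\#\{i:s_i\le4B/m_k\}\le\sum_i\frac{8B}{s_i}\le8BM^2n .$$
But $n=O(R)$ with a constant independent of $k_0$. For large $k_0$ this is a contradiction. ∎

**Remark.** Two neighbouring questions are not settled here. One is whether the ball has a complete and uniformly minimal exponential system; Proposition 7 uses the full basis property. The other is Olevskii's question, recorded in [OC], whether every subset of $\mathbb R$ of finite positive measure has a complete and minimal exponential system.

## References

[A] W. Arveson, *Interpolation problems in nest algebras*, J. Funct. Anal. 20 (1975).

[CRW] R. Coifman, R. Rochberg, G. Weiss, *Factorization theorems for Hardy spaces in several variables*, Ann. of Math. 103 (1976).

[DL] A. Debernardi, N. Lev, *Riesz bases of exponentials for convex polytopes with symmetric faces*, J. Eur. Math. Soc. 24 (2022).

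[F] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[KNO] G. Kozma, S. Nitzan, A. Olevskii, *A set with no Riesz basis of exponentials*, Rev. Mat. Iberoam. 39 (2023), 2007–2016.

[KP] M. Kolountzakis, M. Papadimitrakis, *A class of non-convex polytopes that admit no orthonormal basis of exponentials*, Illinois J. Math. 46 (2002).

[M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.

[N] S. Nitzan, *On uniformly minimal and 'uniformly complete' exponential systems*, arXiv preprint, December 2024.

[NO] S. Nitzan, A. Olevskii, *Revisiting Landau's density theorems for Paley–Wiener spaces*, C. R. Math. 350 (2012).

[OC] J. Ortega-Cerdà, *There are no Riesz bases of exponentials in balls and triangles*, arXiv:2609.18426.

[OU] A. Olevskii, A. Ulanovskii, *Approximation of discrete functions and size of spectrum*, St. Petersburg Math. J. 21 (2010).

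[OZ] T. Olson, R. Zalik, *Nonexistence of a Riesz basis of translates*, in Approximation Theory (Memphis, 1991), Dekker, 1992.

[SC] *Structured coordinate systems in $L^p(\mathbb R)$*, arXiv:2610.18709.

[Sc] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge Univ. Press, 2014.

[Se] A. V. Semenov, *Schauder exponential basis which is not Riesz*, arXiv:2611.10799.

[W] Z. Wan, *Sets with no Riesz bases of exponentials*, arXiv:2609.16674.
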